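\documentclass{article}
\usepackage{amsthm}
\usepackage{amsmath}
\usepackage{amssymb}

\title{Exponential bounds for the number of periodic points:\\
 the standard map and generic entire twist maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\def\RR{\mathbb{R}}
\def\CC{\mathbb{C}}
\def\ZZ{\mathbb{Z}}
\def\TT{\mathbb{T}}
\def\AA{\mathbb{A}}
\def\DD{\mathbb{D}}
\def\cG{{\mathcal G}}
\def\cU{{\mathcal U}}
\def\cV{{\mathcal V}}

\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\Img}{Im}
\DeclareMathOperator{\Real}{Re}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}

\begin{document}
\maketitle

\begin{abstract}
We prove that, for every non-zero parameter, the number of points of period
 $n$ of the Chirikov standard map grows at most exponentially in $n$.
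The same is true for every non-elementary composition of trigonometric shears
 of the two-torus, and for generic trigonometric polynomial maps
 in any dimension.
We also prove that the exponential bound is open, dense and typical
 among twist maps with entire potentials,
 and that it holds for all analytic perturbations, on a fixed complex domain,
 of a surface diffeomorphism at a first homoclinic tangency.
\end{abstract}

\section{Introduction}
\label{sec:introduction}
This article applies plurisubharmonic functions to the problem of
 counting periodic points of transcendental real-analytic maps.
Let $\Fix(f^n)$ be the set of (real) fixed points of the $n$-th iterate
 of a map $f$.
We say that $f$ satisfies (Exp) if there is $C>0$ such that
\begin{equation*}
 \#\Fix(f^n) \leq C^n \quad \text{for all } n \geq 1.
\end{equation*}
In particular, (Exp) requires all of these sets to be finite.
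For algebraic maps, B\'ezout's theorem gives such a bound
 for the isolated periodic points.
This is how Artin and Mazur \cite{AM} obtained their density theorem;
 see \cite{DNT} for meromorphic maps.
In dimension one, an exponential bound holds in the absence of
 flat critical points, by Martens, de Melo and van Strien \cite{MMS}.
Arnold asked for a proof that exponential growth is typical in general
 \cite[Problem 1992-13]{Ar},
 and Kaloshin and Hunt \cite{KH} proved the prevalence of the bound
 $\exp(Cn^{1+\delta})$.

In the topological sense, the results have gone the other way.
Arbitrarily fast growth is generic in the Newhouse domains of
 smooth surface diffeomorphisms (Kaloshin \cite{Ka})
 and in several other open sets \cite{AST,Be}.
Berger \cite{Be} answered Arnold's problem negatively in finite smoothness
 and conjectured the same answer in the analytic category.
Asaoka \cite{As} showed that, near an area-preserving map with a KAM circle,
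 fast growth is typical in the $C^\infty$ category.
He also showed that it is dense in an open set of real-analytic
 Hamiltonian diffeomorphisms of $\TT^2=\RR^2/\ZZ^2$.
Thus analyticity alone implies no bound at all.

Asaoka's theorem leaves two questions.
The first concerns the analytic maps that are actually studied.
The main example is
\begin{equation*}
 f_V(x,y)=(x+y+V(x),\; y+V(x)), \qquad (x,y) \in \TT^2,
\end{equation*}
 which is {\it the standard map} when $V(x)=k\sin 2\pi x$.
It has KAM circles for small $k$, which is the situation of \cite{As},
 and many elliptic islands for a large set of large $k$ \cite{Du}.
It is not algebraic, so B\'ezout's theorem does not apply.
As far as we know, the best available estimate is the bound
 $\exp(Cn^2)$ for non-degenerate periodic points,
 which follows from Khovanskii's theory \cite{Kh}.\footnote{
For the standard map, finiteness of $\Fix(f^n)$ without any bound
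 can also be deduced from Ax's theorem \cite{Ax}.}
The second question concerns genericity.
The topology in \cite{As} lets the complex domain shrink
 and is not a Baire topology.
One would like to know what happens in analytic topologies that are.

Our first result answers the first question.
All trigonometric polynomials in this article are $1$-periodic and real.
Let $\cG$ be the group of area-preserving diffeomorphisms of $\TT^2$
 generated by $SL(2,\ZZ)$ and the shears
\begin{equation*}
 S_V(x,y)=(x,\,y+V(x)),
\end{equation*}
 where $V$ is a trigonometric polynomial.
Compositions of shears approximate every Hamiltonian diffeomorphism
 of $\TT^2$ \cite{BT}.
We call an element of $\cG$ {\it elementary} if it is conjugate in $\cG$
 to an affine map or to a skew product
 $(x,y) \mapsto (\pm x+\alpha, \pm y+bx+V(x))$.
\begin{thm}
\label{thm:shear}
Every non-elementary element of $\cG$ satisfies {\rm (Exp)}.
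So does $f_V$ for every non-constant trigonometric polynomial $V$,
 and in particular the standard map for every $k \neq 0$.
For the standard map with $|k| \geq 1$, we have
\begin{equation*}
 \#\Fix(f_V^n) \leq (C|k|)^n
\end{equation*}
 with an absolute constant $C$.
\end{thm}
The dependence on $k$ is optimal,
 since the anti-integrable limit \cite{AA} provides $(c|k|)^n$
 periodic points when $|k|$ is large.
The first assertion is an analogue of the count of periodic points of
 polynomial automorphisms of the plane by Friedland and Milnor \cite{FM}.

The proof works in every dimension.
We call a trigonometric polynomial map $P:\TT^d \to \RR^d$ {\it coercive} if
 its complex extension satisfies
 $|P(x)|/|\Img x| \to \infty$ as $|\Img x| \to \infty$.
\begin{thm}
\label{thm:higher}
If $P$ is coercive, then the self-map $x \mapsto Ax+P(x)$ of $\TT^d$
 satisfies {\rm (Exp)} for every integer matrix $A$,
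 and so does the map $(x,y) \mapsto (x+y+P(x),y+P(x))$ of $\TT^{2d}$.
For each $D \geq 1$, the maps $P$ with frequencies in $[-D,D]^d$ are coercive
 outside a proper algebraic subset of the space of coefficients.
\end{thm}

We turn to the second question.
Put $\AA=\CC/\ZZ$.
Let $\cV$ be the Fr\'echet space of real entire $1$-periodic functions,
 and let $\overline{\cG}$ be the closure of $\cG$
 in the space of holomorphic self-maps of $\AA^2$.
Both carry the topology of locally uniform convergence,
 and both are Baire spaces.
\begin{thm}
\label{thm:entire}
\begin{enumerate}
\item The condition {\rm (Exp)} holds on an open and dense subset
 of $\overline{\cG}$.
\item The map $f_V$ satisfies {\rm (Exp)} for all $V$ in an open and dense
 subset of $\cV$.
\item Let $\Delta$ be a finite-dimensional closed disk
 and $0 \leq \rho \leq \infty$.
For a generic $C^\rho$ family $(V_\mu)_{\mu \in \Delta}$ in $\cV$,
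 the map $f_{V_\mu}$ satisfies {\rm (Exp)} for Lebesgue almost every $\mu$.
\end{enumerate}
In the first two items, the constant in {\rm (Exp)} is locally uniform.
\end{thm}
Hence, in these spaces, fast growth is nowhere dense,
 even near maps with KAM circles,
 and Arnold's problem has a positive answer for entire potentials.
This is the opposite of what \cite{As} shows for thin complex domains
 and for the $C^\infty$ topology.

The last result holds on any surface and for complex domains of any size.
The {\it limit set} of a diffeomorphism is the closure of the union of
 its $\alpha$- and $\omega$-limit sets.
\begin{thm}
\label{thm:tangency}
Let $f_0$ be a real-analytic diffeomorphism of a closed surface $M$
 whose limit set is hyperbolic.
Assume that the stable and unstable manifolds of a chain recurrent point
 never share an arc through that point.
Let $U$ be a complex neighborhood of $M$ to which $f_0$ extends.
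Then there are $\epsilon,C>0$ such that $\#\Fix(f^n) \leq C^n$
 for all $n \geq 1$ and all real-analytic self-maps $f$ of $M$
 which extend to $U$ and are $\epsilon$-close to $f_0$ on $U$.
\end{thm}
The hypotheses allow cycles with tangencies of any finite order.
They hold at the homoclinic $\Omega$-explosions with a quadratic tangency
 studied in \cite{PT}.
The analytic maps near such an $f_0$ include open sets in the Newhouse domain
 \cite{Ne}, where tangencies of all orders occur \cite{GTS}.
So Kaloshin's theorem has no counterpart there
 once a complex domain is fixed.

We do not treat trigonometric polynomial maps which are
 neither in $\cG$ nor of the form in Theorem \ref{thm:higher}.
Nor do we decide whether the growth rate equals the topological entropy.

The idea of the proof is short.
Along a complex periodic pseudo-orbit $(x_j)$ of $f_V$,
 the imaginary part of $V(x_j)$ is bounded linearly by those of
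 $x_{j-1},x_j,x_{j+1}$,
 whereas $|V(x_j)|$ is exponentially large in $|\Img x_j|$.
Hence the pluriharmonic function $\Real \sum_j V(x_j)^2$ tends to $+\infty$
 at infinity on the set of pseudo-orbits.
There are infinitely many complex periodic orbits in general,
 but this function yields a finite weighted count of them
 which is plurisubharmonic in the jumps of the pseudo-orbit.
The count without jumps is then bounded by its average, which is a volume.

Push-forwards of plurisubharmonic functions are a standard tool
 for polynomial-like maps \cite{DS},
 and estimates by volumes in the space of orbits go back to Gromov \cite{Gr}.
The use of entire extensions to exclude degenerate real behavior
 is in the spirit of Ushiki \cite{Us}.
Section \ref{sec:tangency} uses a complex version of
 Kato's continuum-wise expansiveness \cite{Kat}.

Throughout, $e(x)=\exp(2\pi i x)$, $t^+=\max\{t,0\}$,
 and $C$, $c$ denote positive constants independent of $n$.

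\section{A counting lemma}
\label{sec:counting}
All the theorems rest on the following inequality.
We refer to \cite{Ch} for the basic facts on analytic sets
 and finite maps used in its proof.
\begin{lemma}
\label{lemma:count}
Let $X$ be an open subset of $\AA^N$ or $\CC^N$,
 $D$ a polydisk in $\CC^N$ centered at $0$,
 $F:X \to D$ a holomorphic map,
 and $u \geq 0$ a continuous plurisubharmonic function on $X$.
Assume that $\supp u \cap F^{-1}(K)$ is compact
 for every compact set $K \subset D$.
Then
\begin{equation*}
 \sum_{F(z)=0} u(z) \leq \frac{1}{\vol D}\int_X u\,|\det DF|^2\, d\vol.
\end{equation*}
\end{lemma}
\begin{proof}
Let $Z$ be an irreducible component of a fiber of $F$
 on which $u$ is not identically zero.
The restriction of $u$ to $Z$ has compact support,
 so it attains a positive maximum.
By the maximum principle it is constant, and therefore $Z$ is compact.
Since $\AA^N \cong (\CC^*)^N$, the set $Z$ is a point.
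Thus every point $z$ with $u(z)>0$ is isolated in its fiber.
Let $m(z) \geq 1$ be the local degree of $F$ at such a point.

Fix $\delta>0$, put $v=(u-\delta)^+$, and define
\begin{equation*}
 N(w)=\sum_{F(z)=w,\; u(z)>0} m(z)\,v(z) \qquad (w \in D).
\end{equation*}
We claim that $N$ is plurisubharmonic.
For $w_0 \in D$, the set $F^{-1}(w_0) \cap \{u \geq \delta\}$
 is compact and discrete, so it consists of finitely many points
 $z_1,\dots,z_l$.
There are a ball $D'$ around $w_0$ and disjoint neighborhoods $W_i$ of $z_i$
 such that each $F:W_i \to D'$ is a finite branched covering.
By the compactness assumption, we can shrink $D'$ so that
 $F^{-1}(D') \cap \{u \geq \delta\} \subset \bigcup_i W_i$.
Then $N$ is continuous on $D'$.
Away from the critical values of these coverings,
 it is locally a finite sum of compositions of $v$
 with holomorphic inverse branches of $F$.
The critical values form a proper analytic subset, and the claim follows.

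The sub-mean value inequality and a change of variables give
\begin{equation*}
 \sum_{F(z)=0} v(z) \leq N(0) \leq \frac{1}{\vol D}\int_D N\, d\vol
 =\frac{1}{\vol D}\int_X v\,|\det DF|^2\, d\vol.
\end{equation*}
Letting $\delta \to 0$, we obtain the lemma.
\end{proof}

\section{Trigonometric case}
\label{sec:trig}
We identify $\DD=\{w \in \CC \mid |w|<1/2\}$ with its image in $\AA$.
Norms of vectors are Euclidean in this section.
Theorems \ref{thm:shear} and \ref{thm:higher} will be reduced to
 the following B\'ezout-type estimate.
\begin{prop}
\label{prop:bezout}
For every $K \geq 1$, there is $C$ with the following property.
Let $F:\AA^N \to \AA^N$ and $t=(t_1,\dots,t_{N'}):\AA^N \to \CC^{N'}$
 be holomorphic maps such that $|t|^2 \leq KN$ on $\TT^N$.
Suppose that
\begin{align}
\label{eqn:coercive}
 |\Img t(z)|^2+|\Img z|^2 & \leq \tfrac{1}{4}|t(z)|^2+KN,\\
\label{eqn:jacobian}
 |\det DF(z)| & \leq K^N \exp\Big(K\sum_i |\Img z_i|\Big)
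\end{align}
 for all $z$ in $X=F^{-1}(\DD^N)$.
Then $F$ has at most $C^N$ zeros on $\TT^N$.
\end{prop}
\begin{proof}
Put $\Phi=\sum_i t_i^2$ and $u=(KN+1-\Real\Phi)^+$.
The function $u$ is plurisubharmonic, and $u \geq 1$ on $\TT^N$.
By (\ref{eqn:coercive}), on $X$ we have
\begin{equation*}
 \Real\Phi=|t|^2-2|\Img t|^2 \geq \tfrac{1}{2}|t|^2-2KN.
\end{equation*}
Hence $u \leq 4KN$ on $X$.
On $X \cap \{\Real\Phi \leq KN+1\}$, this inequality and (\ref{eqn:coercive})
 also give
\begin{equation}
\label{eqn:support}
 |t|^2 \leq 8KN, \qquad |\Img z|^2 \leq 3KN.
\end{equation}
The second bound defines a compact subset of $\AA^N$.
So $u$ satisfies the assumption of Lemma \ref{lemma:count} on $X$.

The volume of this compact set is at most
\begin{equation*}
 e^{3KN}\int_{\AA^N} e^{-|\Img z|^2}\, d\vol=e^{3KN}\pi^{N/2}.
\end{equation*}
On it, we have $\sum_i|\Img z_i| \leq \sqrt{3K}\,N$,
 so (\ref{eqn:jacobian}) bounds $|\det DF|$ by $C^N$ on $\supp u \cap X$.
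Since $\vol \DD^N=(\pi/4)^N$, Lemma \ref{lemma:count} gives the result.
\end{proof}

\subsection{Compositions of shears}
We first bring elements of $\cG$ to a normal form, as in \cite{FM}.
Call a word
\begin{equation}
\label{eqn:word}
 B_r \circ S_{V_r} \circ \dots \circ B_1 \circ S_{V_1} \qquad (r \geq 1)
\end{equation}
 {\it reduced} if every $V_j$ is non-constant and every $B_j$
 is an affine element of $\cG$ which does not preserve the vertical direction.
For non-constant $V$, the map $f_V$ is a reduced word with $r=1$
 and $B_1(x,y)=(x+y,y)$.
\begin{lemma}
\label{lemma:reduced}
Every non-elementary element of $\cG$ is conjugate to a reduced word.
\end{lemma}
\begin{proof}
Choose a conjugate of the form (\ref{eqn:word}), with affine $B_j$
 and with $r$ minimal.
Cyclic permutations of the word are conjugations.
If some $V_j$ were constant, then $S_{V_j}$ would be affine,
 and either the element would be affine or $r$ could be decreased.
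Suppose that some $B_j$ preserves the vertical direction, so that
 $B_j(x,y)=(\sigma x+\alpha,\sigma y+bx+\beta)$ with $\sigma=\pm 1$.
If $r=1$, the element is elementary.
If $r \geq 2$, we may assume $j<r$.
Then $S_{V_{j+1}} \circ B_j=B_j \circ S_W$
 with $W(x)=\sigma V_{j+1}(\sigma x+\alpha)$,
 and again $r$ can be decreased.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:shear}]
Let $f$ be a reduced word.
Extend $B_j$ and $V_j$ periodically in $j$, and put $N=2rn$.
For $z=(z_j)_{j \in \ZZ/rn\ZZ}$ with $z_j=(x_j,y_j) \in \AA^2$, define
\begin{equation*}
 F(z)_j=z_{j+1}-B_j \circ S_{V_j}(z_j), \qquad t_j(z)=V_j(x_j).
\end{equation*}
The zeros of $F$ on $\TT^N$ correspond bijectively to
 the points of $\Fix(f^n)$.
Each of the two rows of $DF$ with index $j$ has norm at most
 $C\exp(C|\Img x_j|)$.
So Hadamard's inequality gives (\ref{eqn:jacobian}).

Let $z \in X$ and put $w_j=y_j+t_j$.
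The coefficient of $w_j$ in the first component of $B_j(x_j,w_j)$
 is a non-zero integer, because the word is reduced.
The two components of the condition $F(z)_j \in \DD^2$ therefore give
\begin{align*}
 |\Img w_j| & \leq C(|\Img x_j|+|\Img x_{j+1}|+1),\\
 |\Img y_{j+1}| & \leq C(|\Img x_j|+|\Img w_j|+1).
\end{align*}
Since $t_j=w_j-y_j$, we obtain
\begin{equation*}
 |\Img t|^2+|\Img z|^2 \leq C_1\Big(N+\sum_j|\Img x_j|^2\Big).
\end{equation*}
A non-constant real trigonometric polynomial grows exponentially
 at both ends of $\AA$.
Hence $C_1|\Img x|^2 \leq |V_j(x)|^2/4+C$ for all $x \in \AA$,
 and (\ref{eqn:coercive}) holds with $K$ independent of $n$.
By Proposition \ref{prop:bezout}, $f$ satisfies (Exp).
With Lemma \ref{lemma:reduced}, this proves the first two assertions.

Now let $V(x)=k\sin 2\pi x$ with $|k| \geq 1$.
In the rest of the proof, all constants are absolute.
Along an orbit of $f_V$ we have $y_j=x_j-x_{j-1}$.
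So $\Fix(f_V^n)$ corresponds to the zeros on $\TT^n$ of
\begin{equation*}
 F(x)_j=x_{j+1}-2x_j+x_{j-1}-V(x_j) \qquad (j \in \ZZ/n\ZZ).
\end{equation*}
Put $t_j=\sin 2\pi x_j$.
On $X=F^{-1}(\DD^n)$, we have
\begin{equation*}
 |\Img t|^2 \leq \sum_j|\Img V(x_j)|^2 \leq C(n+|\Img x|^2).
\end{equation*}
Thus (\ref{eqn:coercive}) holds with an absolute constant $K$.
Take $u$ as in the proof of Proposition \ref{prop:bezout}.
By (\ref{eqn:support}), we have $\sum_j \psi(x_j) \leq Cn$
 on $\supp u \cap X$, where
\begin{equation*}
 \psi(x)=|\Img x|^2+|\Img V(x)|^2+k^{-2}|\Real V(x)|^2.
\end{equation*}
Moreover $|\det DF|^2 \leq C^n \prod_j(1+|V'(x_j)|^2)$.
Lemma \ref{lemma:count} then yields
\begin{equation*}
 \#\Fix(f_V^n) \leq C^n
 \Big(\int_\AA (1+|V'|^2)\,e^{-\psi}\,d\vol\Big)^n.
\end{equation*}
The map $V:\AA \to \CC$ has degree two, so the integral is at most
\begin{equation*}
 \sqrt{\pi}+2\int_\CC e^{-|\Img \zeta|^2-k^{-2}|\Real \zeta|^2}\,d\vol
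 =\sqrt{\pi}+2\pi|k|. \qedhere
\end{equation*}
\end{proof}

\subsection{Higher dimensions}
\begin{proof}[Proof of Theorem \ref{thm:higher}]
Put $N=dn$.
For $x=(x_j)_{j \in \ZZ/n\ZZ}$ with $x_j \in \AA^d$,
 let $t(x)=(P(x_j))_j$ and define $F(x)_j$ to be
\begin{equation*}
 x_{j+1}-Ax_j-P(x_j) \quad\text{or}\quad x_{j+1}-2x_j+x_{j-1}-P(x_j),
\end{equation*}
 according to the map under consideration.
Hadamard's inequality gives (\ref{eqn:jacobian}).
On $X$, we have $|\Img t|^2 \leq C(N+|\Img x|^2)$,
 so the coercivity of $P$ gives (\ref{eqn:coercive}).
Proposition \ref{prop:bezout} proves the first assertion.

For the second, put $w_l=e(x_l)$.
The components of $(w_1\cdots w_d)^D P$ are sections of the line bundle
 of multidegree $(2D,\dots,2D)$ on $(\mathbb{P}^1)^d$.
This bundle has no base points,
 and $Z=(\mathbb{P}^1)^d \setminus (\CC^*)^d$ has dimension $d-1$.
Hence the $d$-tuples of sections with a common zero on $Z$
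 form a proper complex algebraic subset of the space of all $d$-tuples.
The real maps $P$ are a real form of this space,
 so they meet the subset in a proper real algebraic subset.
If there is no common zero on $Z$, then, by compactness,
 $|P(x)| \geq c\exp(2\pi D\sum_l|\Img x_l|)$ for large $|\Img x|$.
\end{proof}

\section{Entire case}
\label{sec:entire}
The estimate (\ref{eqn:support}) controls $|\Img z_j|$ only on average
 over $j$.
It is therefore not stable under perturbations which are small
 on a fixed compact set.
In this section we show that, under an additional generic condition,
 the pseudo-orbits that can be joined to real ones
 satisfy a bound for each $j$ separately.

\subsection{Admissible compositions}
For $b \in \ZZ$ and a trigonometric polynomial $V$, put
\begin{equation*}
 g(x)=bx+V(x), \qquad H_g(x,y)=(y,\,g(y)-x).
\end{equation*}
The map $H_0$ has order four, and $H_0^{-1} \circ H_g(x,y)=(x-g(y),y)$.
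Hence $\cG$ is exactly the set of finite compositions of maps $H_g$.
The map $f_V$ is conjugate to $H_{2x+V}$ by $(x,y) \mapsto (x-y,x)$.

Suppose that $V$ has degree $D \geq 1$,
 and let $a \neq 0$ be its coefficient of $e(-Dx)$.
Then $V(\bar{x})=\overline{V(x)}$ and
\begin{equation}
\label{eqn:asymptotic}
 V(x)=a\,e(-Dx)\,(1+O(e^{-2\pi \Img x})) \qquad (\Img x \to +\infty).
\end{equation}
Put
\begin{equation*}
 \Gamma(g)=\{\xi \in \RR \mid a\,e(-D\xi) \in \RR\}.
\end{equation*}
This is a coset of $(2D)^{-1}\ZZ$.
The function $g:\CC \to \CC$ has finitely many critical values modulo $\ZZ$.

We call $H_{g_r} \circ \dots \circ H_{g_1}$ {\it admissible}
 if the following hold for every $j \in \ZZ/r\ZZ$:
 the trigonometric polynomial $V_j$ in $g_j$ is non-constant,
 and no critical value of $g_j$ has its real part in
 $\Gamma(g_{j-1})+\Gamma(g_{j+1})$.
Adding a constant to $V_j$ translates the critical values of $g_j$
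 and does not change $\Gamma(g_j)$.
So, once all $V_j$ are non-constant,
 adding constants outside a discrete set makes the composition admissible.

Put $\AA_R=\{x \in \AA \mid |\Img x|<R\}$.
Distances in $\AA^2$ are measured coordinatewise.
\begin{prop}
\label{prop:robust}
Let $f_0$ be an admissible composition.
There are $R,\epsilon,C>0$ such that $\#\Fix(f^n) \leq C^n$
 for all $n \geq 1$ and all self-maps $f$ of $\TT^2$
 which extend holomorphically to $\AA_{R+1}^2$
 and are $\epsilon$-close to $f_0$ there.
\end{prop}
\begin{proof}[Proof of Theorem \ref{thm:entire}
 from Proposition \ref{prop:robust}]
By the remarks above, the admissible compositions are dense in $\cG$,
 and the trigonometric polynomials $V$ for which $H_{2x+V}$ is admissible
 are dense in $\cV$.
The first two items follow.

Let $\cU \subset \cV$ be the union of the open neighborhoods of such $V$
 given by the proposition.
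For $\delta>0$, consider the families for which
 $\{\mu \mid V_\mu \notin \cU\}$ has Lebesgue measure less than $\delta$.
They form an open set, by the inner regularity of the measure.
To see that this set is dense, approximate a given family by
 truncating its Fourier series and adding a small multiple of a
 higher harmonic.
We obtain a family $(W_\mu)$ of non-constant trigonometric polynomials.
For each $\mu$, we have $W_\mu+\beta \in \cU$
 for all $\beta \in \RR$ outside a discrete set.
By Fubini's theorem, for almost every $\beta$,
 we have $W_\mu+\beta \in \cU$ for almost every $\mu$.
This proves density.
Intersecting over $\delta=1,1/2,1/3,\dots$, we obtain the third item.
\end{proof}

\subsection{Paths of pseudo-orbits}
The first lemma says that a path cannot travel far in the real direction
 while its image under $g$ stays in a comb avoiding the critical values.
\begin{lemma}
\label{lemma:comb}
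Let $g(x)=bx+V(x)$ with $V$ non-constant, and let $\eta>0$.
Let $\Gamma \subset \RR$ be a $\ZZ$-invariant set at distance at least $5\eta$
 from the real parts of the critical values of $g$.
There are $H,L>0$ with the following property.
Put
\begin{equation*}
 S=\{\zeta \in \CC \mid \Img\zeta>H\} \cup
 \{\zeta \in \CC \mid \dist(\Real\zeta,\Gamma)<4\eta\}.
\end{equation*}
If $x(s)$ is a path in $\CC$ such that $g(x(s)) \in S$ and
 $\Img g(x(s)) \geq -3$ for all $s$,
 then $\Real x(s)$ varies by at most $L$.
\end{lemma}
\begin{proof}
Choose $\xi_\pm \in \RR$ such that $a\,e(-D\xi_\pm)$ is a positive multiple
 of $\mp i$.
By (\ref{eqn:asymptotic}), $\Img g$ tends to $-\infty$ along both half-lines
 $\xi_\pm \pm i[0,\infty)$.
Take $H>0$ larger than the supremum of $\Img g$ on these half-lines
 and larger than the imaginary parts of all critical values.

The open set $S$ is simply connected and $\ZZ$-invariant,
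 and its closure contains no critical value.
The function $g'$ is $1$-periodic and tends to infinity with $|\Img x|$.
It follows that $|g'| \geq c>0$ on $g^{-1}(S)$.
Hence every local inverse of $g$ can be continued along
 every piecewise smooth path in $S$.
By the monodromy theorem, there is an inverse branch $\varphi:S \to \CC$
 such that $|\varphi'| \leq 1/c$ and $x(s)=\varphi(g(x(s)))$.

Let $\Pi=\{\Img\zeta>H\}$.
Since $\Img g$ is $1$-periodic and vanishes on $\RR$,
 the connected set $\varphi(\Pi)$ avoids $\RR$
 and all integer translates of the two half-lines.
So its real parts lie in an interval of length $1$.
Each point $g(x(s))$ is joined to $\Pi$ inside $S$
 by a vertical segment of length at most $H+4$.
We can therefore take $L=1+2(H+4)/c$.
\end{proof}

Fix an admissible composition $f_0=H_{g_r} \circ \dots \circ H_{g_1}$,
 and extend $g_j$ periodically to $j \in \ZZ$.
\begin{lemma}
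\label{lemma:barrier}
There are $0<\eta<1/2$ and $R>2$ with the following property.
Let $x_j:[0,1] \to \CC$, $j \in \ZZ$, be paths such that
 $x_j(0) \in \RR$, $|\Img x_j| \leq R$, and
\begin{equation}
\label{eqn:pseudo}
 \dist(x_{j+1}+x_{j-1}-g_j(x_j),\,\ZZ) \leq \eta
\end{equation}
 on $[0,1]$ for all $j$.
Then $|\Img x_j|<R-1$ on $[0,1]$ for all $j$.
\end{lemma}
\begin{proof}
Write $\Gamma_j=\Gamma(g_j)$.
Choose $\eta$ less than a quarter of the spacing of each $\Gamma_j$,
 and so small that Lemma \ref{lemma:comb} applies to each $g_j$
 with $\Gamma=\Gamma_{j-1}+\Gamma_{j+1}$.
This is possible by admissibility.
Let $H$ and $L$ be the largest of the resulting constants,
 and let $R$ be large.

By (\ref{eqn:pseudo}), we have $|\Img V_j(x_j)| \leq CR$.
If $|\Img x_j| \geq R/4$, then $|V_j(x_j)|$ is exponentially large in $R$,
 so $V_j(x_j)$ has argument close to $0$ or $\pi$.
Thus, by (\ref{eqn:asymptotic}) and its complex conjugate,
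\begin{equation}
\label{eqn:channel}
 |\Img x_j| \geq R/4 \quad\Longrightarrow\quad
 \dist(\Real x_j,\Gamma_j) \leq \eta.
\end{equation}

Suppose that $|\Img x_j|$ reaches $R-1$ for some $j$.
After conjugating all the paths if necessary,
 there is an interval $I \subset [0,1]$ on which $\Img x_j$
 goes from $R-2$ to $R-1$ and stays between these values.
By (\ref{eqn:channel}), $x_j$ moves by at most $2$ on $I$.
By (\ref{eqn:asymptotic}), $V_j(x_j)$ changes by at least $ce^{2\pi R}$.
The nearest integer in (\ref{eqn:pseudo}) is constant along the path.
Hence one of $x_{j+1}$ and $x_{j-1}$ changes by at least $e^R$ on $I$.
As the imaginary parts are bounded by $R$,
 its real part varies by more than $L$.
The assumptions are symmetric under reversal of the indices,
 so we may assume that this happens for $x_{j+1}$.

Put $\zeta=g_{j+1}(x_{j+1})$.
By (\ref{eqn:pseudo}), $\zeta$ is within $\eta$ of $x_j+x_{j+2}+\ZZ$.
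On $I$, this gives $\Img\zeta \geq (R-2)-R-\eta \geq -3$.
At a point of $I$ where $\Img\zeta \leq H$, we have
\begin{equation*}
 \Img x_{j+2} \leq H-(R-2)+\eta \leq -R/4.
\end{equation*}
Then (\ref{eqn:channel}) applies to both $x_j$ and $x_{j+2}$,
 and $\dist(\Real\zeta,\Gamma_j+\Gamma_{j+2}) \leq 3\eta$.
Thus the path $x_{j+1}|_I$ satisfies the assumptions of
 Lemma \ref{lemma:comb}.
Its real part varies by at most $L$, which is a contradiction.
\end{proof}

\subsection{Proof of Proposition \ref{prop:robust}}
Take $\eta$ and $R$ from Lemma \ref{lemma:barrier} and put $\epsilon=\eta/4$.
For $z \in \AA^2$, define $\xi_0(z),\dots,\xi_{r+1}(z) \in \AA$ by
\begin{equation*}
 z=(\xi_0,\xi_1), \qquad \xi_{j+1}=g_j(\xi_j)-\xi_{j-1}
 \quad (1 \leq j \leq r).
\end{equation*}
Then $f_0(z)=(\xi_r,\xi_{r+1})$.
Let $\Omega$ be the set of $z$ such that $\xi_0(z),\dots,\xi_{r+1}(z)$
 all lie in $\AA_R$.
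For $f$ as in the proposition, define $F:\Omega^n \to \AA^{2n}$ by
\begin{equation*}
 F(z)_i=z_{i+1}-f(z_i) \qquad (i \in \ZZ/n\ZZ).
\end{equation*}
Let $D$ be the polydisk of radius $\epsilon$ centered at $0$.
Let $X$ be the union of the connected components of $F^{-1}(D)$
 which contain a real zero of $F$.

Every point of $X$ is joined to a real point by a path $z(s)$ in $X$.
Along this path, $z_{i+1}$ is $2\epsilon$-close to $f_0(z_i)$.
Put $x_{ir+j}=\xi_j(z_i)$ for $1 \leq j \leq r$,
 and lift these paths to $\CC$.
The points $\xi_0(z_i)$ and $\xi_{r+1}(z_i)$ are $2\epsilon$-close
 to $x_{ir}$ and $x_{ir+r+1}$, respectively.
So (\ref{eqn:pseudo}) holds.
By Lemma \ref{lemma:barrier}, we have $|\Img\xi_j(z_i)| \leq R-1/2$
 for all $i$ and all $0 \leq j \leq r+1$.
Thus $X$ is relatively compact in $\Omega^n$.
Since $X$ is closed in $F^{-1}(D)$, the map $F:X \to D$ is proper.

We apply Lemma \ref{lemma:count} with $u=1$.
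The volume of $X$ is at most $(2R)^{2n}$,
 and that of $D$ is $(\pi\epsilon^2)^{2n}$.
By Cauchy's estimate, $Df$ is bounded on $\AA_R^2$ uniformly in $f$,
 so $|\det DF| \leq C^n$ by Hadamard's inequality.
Every point of $\Fix(f^n)$ gives a distinct zero of $F$ in $X$.
The proposition follows. \qed

\section{Homoclinic tangencies}
\label{sec:tangency}
In this section we prove Theorem \ref{thm:tangency}.
We fix a Hermitian metric, with distance $d$, on a complexification of $M$.
Let $r>0$ be so small that the $3r$-neighborhood of $M$
 is relatively compact in $U$ and $f_0$ is injective on it.
We will decrease $r$ finitely many times.
For $x \in M$, let $W(x)$ be the set of complex points $z$
 having a full $f_0$-orbit with $d(f_0^j(z),f_0^j(x)) \leq r$
 for all $j \in \ZZ$.
\begin{lemma}
\label{lemma:isolated}
If $r$ is small enough,
 every chain recurrent point $x$ of $f_0$ is isolated in $W(x)$.
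\end{lemma}
\begin{proof}
We apply the Hadamard--Perron theorem to the holomorphic extension of $f_0$.
It gives $r>0$ and a neighborhood $O \subset M$ of the limit set
 with the following property.
If the forward orbit of $y$ stays in $O$,
 then the complex points whose forward orbits stay $r$-close to it
 lie in the complexification of the local stable manifold of $y$.
Every $x \in M$ has a forward iterate of this kind.
Pulling back, we see that $W(x)$ is contained, near $x$,
 in the complexified stable manifold of $x$.
In the same way, it is contained near $x$
 in the complexified unstable manifold.

If one of these manifolds is a point, we are done.
If the stable manifold is two-dimensional,
 then $x$ is attracted to a periodic sink.
Being chain recurrent, $x$ belongs to this sink,
 and its unstable manifold is a point.
The case of a two-dimensional unstable manifold is symmetric.
In the remaining case, both manifolds are analytic curves,
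 with distinct germs at $x$ by assumption.
Their complexifications then have an isolated intersection at $x$.
\end{proof}

\begin{lemma}
\label{lemma:continuum}
There is $\epsilon>0$ with the following property.
Let $f$ be $\epsilon$-close to $f_0$ on $U$,
 and let $(p_j)_{j \in \ZZ}$ be a real periodic orbit of $f$.
Let $z_j(s)$, $s \in [0,1]$, be complex paths such that
\begin{equation*}
 z_j(0)=p_j, \qquad d(z_j(s),p_j) \leq r, \qquad
 d(z_{j+1}(s),f(z_j(s))) \leq \epsilon
\end{equation*}
 for all $j$ and $s$.
Then $d(z_j(s),p_j)<r/2$ for all $j$ and $s$.
\end{lemma}
\begin{proof}
Otherwise there are counterexamples with $\epsilon \to 0$.
After shifting the indices, the conclusion fails at $j=0$ in each of them.
Each counterexample defines a compact connected set of sequences $(z_j(s))_j$
 in the compact metrizable space $Q^\ZZ$,
 where $Q$ is the closed $r$-neighborhood of $M$.
Along a subsequence, these sets converge in the Hausdorff topology
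 to a connected set,
 and the sequences $(p_j)$ converge to the $f_0$-orbit of a point $x \in M$.
The point $x$ is chain recurrent,
 as a limit of periodic pseudo-orbits whose jumps tend to zero.

The limit set of sequences consists of full complex orbits of $f_0$
 which stay $r$-close to the orbit of $x$.
Its projection to the coordinate $j=0$ is a connected subset of $W(x)$.
It contains $x$ and a point at distance at least $r/2$ from $x$.
This contradicts Lemma \ref{lemma:isolated}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:tangency}]
Choose a finite $r/10$-dense subset $E$ of $M$.
Let $\Lambda$ be a Lipschitz constant of $f_0$ near $M$.
If $r$ was chosen small enough, then for each $a \in E$
 there is a holomorphic chart $\chi_a$ defined on a neighborhood
 of the closed complex ball of radius $(\Lambda+3)r$ around $a$.
Take $\epsilon<r$ as in Lemma \ref{lemma:continuum},
 and let $f$ be $\epsilon$-close to $f_0$ on $U$.

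Every real orbit of period dividing $n$ is $r/10$-close to a sequence
 $(a_j)_{j \in \ZZ/n\ZZ}$ in $E$, and there are $(\#E)^n$ sequences.
Fix one which is close to at least one such orbit.
Let $\Omega$ be the product of the complex balls of radius $4r/5$
 around the points $a_j$.
We regard it as an open subset of $\CC^{2n}$ through the charts, and define
\begin{equation*}
 F(z)_j=\chi_{a_{j+1}}(z_{j+1})-\chi_{a_{j+1}}(f(z_j))
 \qquad (z \in \Omega).
\end{equation*}
Let $D$ be a polydisk centered at $0$,
 of radius independent of $n$ and $f$, so small that $F(z) \in D$ implies
 $d(z_{j+1},f(z_j)) \leq \epsilon$ for all $j$.
Let $X$ be the union of the components of $F^{-1}(D)$
 which contain a real periodic orbit $r/10$-close to $(a_j)$.

By Lemma \ref{lemma:continuum},
 every $z \in X$ satisfies $d(z_j,a_j) \leq 3r/5$ for all $j$.
Hence $F:X \to D$ is proper.
We have $\vol X \leq C^n$ and $\vol D \geq c^n$,
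 and the inequalities of Cauchy and Hadamard give $|\det DF| \leq C^n$ on $X$.
By Lemma \ref{lemma:count} with $u=1$,
 at most $C^n$ real orbits of period dividing $n$
 are $r/10$-close to $(a_j)$.
Summing over the sequences completes the proof.
\end{proof}

\end{document}
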